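\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\df}{\operatorname{def}}
\newcommand{\sub}{\mathcal S}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}

\title{Almost-Quadratic Envy-Free Cake Cutting with Free Disposal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how many queries are needed to divide a cake among $n$ agents with no envy at all, when some of the cake may be discarded. The first bounded protocols for this task were exponential in $n$, and the recently published polynomial bounds have degree five or more. We prove that the answer is $n^{2+o(1)}$. For arbitrary additive non-atomic valuations, we give deterministic, exactly envy-free protocols that: (1) give each agent a connected piece worth at least $1/((3+o(1))n)$, using $n^{2+o(1)}$ queries; (2) allocate all but an $\epsilon$ fraction of the cake, as measured by every agent, using $n^{2+o(1)}\log(1/\epsilon)$ queries. The exponent is optimal, since $\Omega(n^2)$ queries are needed to allocate anything of value without envy. Both protocols rest on an algorithm for matching markets with arbitrary monotone utilities, whose number of queries is almost linear in the number of edges.
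\end{abstract}

\section{Introduction}

In cake cutting, an interval is to be shared by $n$ agents who value its parts differently. A division is \emph{envy-free} if nobody prefers another agent's piece to her own, and \emph{proportional} if everybody gets at least $1/n$ of the total value. A protocol learns the valuations through queries, and its cost is the number of queries.

The deterministic cost of proportionality is $\Theta(n\log n)$. The cost of envy-freeness is much less clear. If the whole cake must be divided into connected pieces, no finite protocol exists for three or more agents \cite{Str}. With disconnected pieces, polynomial protocols were found only this year \cite{MS,FH,Aziz}, and their bounds are far above the lower bound of $\Omega(n^2)$ \cite{Pro}.

Segal-Halevi, Hassidim and Aumann \cite{SHA} proposed to gain speed through \emph{free disposal}: the protocol may leave cake unallocated, provided that each agent gets a guaranteed value. They obtained bounded protocols for any number of agents, with connected and with disconnected pieces, at exponential cost. This raises the question that we answer here:
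\begin{quote}
How fast can exact envy-freeness be attained when free disposal is allowed?
\end{quote}
Just checking an allocation, by asking each agent about each piece, takes about $n^2$ queries. We show that finding one costs only a factor of $n^{o(1)}$ more.

\subsection{Results}

All our protocols are deterministic and exactly envy-free. We write $\sub(m)$ for a factor of the form $\exp(O(\sqrt{\log m\log\log m}))=m^{o(1)}$.

\begin{theorem}[Section \ref{sec:con}]\label{thm:con}
With free disposal, $n^2\sub(n)$ queries suffice to find an envy-free allocation that gives each agent a single interval worth at least $1/M_n$ to her, where $M_n\le 4n$ and $M_n=(3+o(1))n$.
\end{theorem}

The protocol of \cite{SHA} guarantees $1/2^{n-1}$ using $O(n2^n)$ queries, and that of Aziz and Mackenzie \cite{AM} guarantees $1/(3n)$ using $n^{O(n)}$ queries.

When the pieces may be disconnected, the discarded part can be made arbitrarily small.

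\begin{theorem}[Section \ref{sec:dis}]\label{thm:dis}
For every $\epsilon\in(0,1/2]$, $n^2\sub(n)\log(1/\epsilon)$ queries suffice to find an envy-free allocation whose unallocated part is worth at most $\epsilon$ to every agent. In particular, every agent gets at least $(1-\epsilon)/n$. The allocation has $O(n\log(n/\epsilon))$ intervals in total.
\end{theorem}

The exponent $2$ cannot be improved in either theorem. This follows by adapting the known lower-bound arguments for complete allocations \cite{Pro,FH}.

\begin{theorem}[Section \ref{sec:low}]\label{thm:low}
A deterministic protocol that always returns an envy-free allocation in which some agent gets positive value needs at least $n(n-1)/2$ queries in the worst case.
\end{theorem}

Most of the work goes into one subroutine, which trims given pieces until there is no envy. We treat it as a matching market in which the price of a piece is the amount cut off. We show that such a market can be solved with almost linearly many queries if there is a little slack between supply and demand (Theorem \ref{thm:market}). The slack concerns only the number of pieces. Every comparison of values remains exact.

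Table \ref{tab} places these results among earlier ones.

\begin{table}[ht]
\centering\small
\begin{tabular}{|l|c|c|c|c|}
\hline
Source & Pieces & Value per agent & Waste & Queries\\
\hline
\cite{SHA} & connected & $1/2^{n-1}$ & allowed & $O(n2^n)$\\
\cite{AM} & connected & $1/(3n)$ & allowed & $n^{O(n)}$\\
Theorem \ref{thm:con} & connected & $1/((3+o(1))n)$ & allowed & $n^{2+o(1)}$\\
\hline
\cite{SHA} & disconnected & $(1-\epsilon)/n$ & allowed & $O(n4^n\log(1/\epsilon))$\\
\cite{YB} & disconnected & $1/n$ & none & $n^{O(1)}2^n$\\
\cite{FH} & disconnected & $1/n$ & none & $O(n^{12}\log n)$ expected\\
\cite{Aziz} & disconnected & $1/n$ & none & $O(n^6\log n)$\\
Note reported in \cite{Aziz} & disconnected & $1/n$ & none & $\widetilde O(n^5)$ expected\\
Theorem \ref{thm:dis} & disconnected & $(1-\epsilon)/n$ & at most $\epsilon$ & $n^{2+o(1)}\log(1/\epsilon)$\\
\hline
\end{tabular}
\caption{Exactly envy-free protocols for $n$ agents.}\label{tab}
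\end{table}

\subsection{Related work}

\subsubsection{Free disposal}
Saberi and Wang \cite{SW} used free disposal for four agents. The general study began with \cite{SHA}, from which we take the plan of trimming pieces until the preference graph satisfies Hall's condition. The factor $3$ in Theorem \ref{thm:con} comes from a count similar to that of \cite{AM}.

\subsubsection{Dividing the entire cake}
The first bounded protocol for $n$ agents \cite{AM} used a tower of exponentials. Ye and Bai \cite{YB} reached a single exponential. Mackenzie and Suzuki \cite{MS} gave a randomized polynomial protocol, as well as a randomized polynomial protocol for the task of Theorem \ref{thm:dis}. Farhadi and Hajiaghayi \cite{FH} lowered the degree. Aziz \cite{Aziz} gave a deterministic protocol with $O(n^6\log n)$ queries, and reports a research note of Mackenzie and Suzuki with $\widetilde O(n^5)$ expected queries. These protocols allocate the whole cake, which ours do not.

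\subsubsection{Matching markets}
Our markets are those of Demange and Gale \cite{DG}, and Lemmas \ref{lem:comp} and \ref{lem:patch} are variants of their decomposition argument. Alaei, Jain and Malekian \cite{AJM} compute equilibria by an exponential recursion. The closest work is \cite{Aziz}, which relates trimming to these equilibria and performs one exact trimming of $n$ pieces with $O(n^5\log n)$ queries. It does so by halving a pool of candidate assignments that share a grid of queries. Our method is different, and it needs spare pieces.

\subsubsection{Techniques}
The iteration in Section \ref{sec:sand} is modeled on matrix scaling \cite{Sin} and on the distributional recursions of random assignment \cite{Ald}. Rounding monotone functions to keep them small is familiar from approximate counting \cite{SVV}. Section \ref{sec:near} borrows three ideas from graph algorithms: region growing \cite{LR}, recursion on small embedded expanders \cite{CGL}, and entropy as a measure of progress under edge deletions \cite{CST}. Section \ref{sec:con} uses a moving-knife sweep as in \cite{DS}.

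\subsection{Paper structure}
Section \ref{sec:model} fixes the model and Section \ref{sec:tools} develops the basic tools. Sections \ref{sec:near} and \ref{sec:slack} build the trimming subroutine from them. Sections \ref{sec:con}--\ref{sec:low} prove Theorems \ref{thm:con}--\ref{thm:low}. Appendix \ref{app} handles intervals of value zero.

\section{Model and Notation}\label{sec:model}

The cake is $[0,1]$. Agent $i$ has a non-atomic probability measure $V_i$ on it. A \emph{piece} is a finite union of intervals. An \emph{allocation} consists of pieces $X_1,\dots,X_n$ that are disjoint up to endpoints and need not cover the cake. It is \emph{envy-free} if $V_i(X_i)\ge V_i(X_j)$ for all $i,j$.

We use the queries of Robertson and Webb \cite{RW}. An \emph{eval} query returns $V_i([a,b])$. A \emph{mark} query, given $a$ and a feasible value $t$, returns some $b$ with $V_i([a,b])=t$. Only queries are counted, and computation between queries is unrestricted.

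An agent is \emph{hungry} if every interval of positive length has positive value to her. We prove the upper bounds for hungry agents. Appendix \ref{app} shows that this loses no generality.

\section{Tools}\label{sec:tools}

\subsection{Markets}

A \emph{market} is a finite bipartite graph with sides $A$ (agents) and $I$ (items). Each vertex $v$ has a \emph{reserve} $r_v\in\mathbb R$ and a weight $c_v>0$. Weights are $1$ unless stated otherwise, and $c(S)$ is the total weight of a set $S$. Each edge $uv$ has a decreasing homeomorphism $f_{uv}:\mathbb R\to\mathbb R$, with $f_{vu}=f_{uv}^{-1}$. A \emph{probe} evaluates one of these maps at one point. The two sides play symmetric roles.

Let $x$ assign a real number to each vertex. The edge $uv$ is \emph{violated} at $x$ if $x_v<f_{uv}(x_u)$, and \emph{tight} if equality holds. An \emph{outcome} is a vector $x\ge r$ with no violated edge. A vertex is \emph{raised} if $x_v>r_v$. We write $N_x(S)$ for the set of vertices joined to $S$ by tight edges.

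In the application, $x_j$ is the length trimmed from item $j$, $f_{ji}(x_j)$ is agent $i$'s value of what remains, and $x_i$ is her utility. The tight edges then form the preference graph of \cite{SHA}.

An outcome is \emph{$(A,\lambda)$-expanding} if $c(N_x(S))\ge\lambda c(S)$ for every set $S$ of raised vertices of $A$. We define \emph{$(I,\lambda)$-expanding} in the same way. A \emph{$\lambda$-equilibrium} is an outcome that is both $(A,\lambda)$-expanding and $(I,1/\lambda)$-expanding.

For unit weights, the \emph{deficiency} $\df_r(x)$ is the least number of raised vertices missed by a matching of tight edges. We use three known facts.
\begin{itemize}
\item \emph{Existence} \cite{DG,AJM}. Every market with unit weights has an outcome of deficiency $0$. (Those papers use complete graphs. A missing edge can be replaced by one that is neither violated nor tight at $r$.)
\item \emph{Hall's theorem with defect.} If every $S\subseteq S_0$ has at least $|S|-d$ neighbors, then some matching misses at most $d$ vertices of $S_0$.
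\item \emph{The Mendelsohn--Dulmage theorem.} If one matching covers $S\subseteq A$ and another covers $T\subseteq I$, then some matching covers $S\cup T$.
\end{itemize}

\begin{lemma}
Every weighted market has a $\lambda$-equilibrium for every $\lambda>0$.
\end{lemma}
\begin{proof}
First let $\lambda$ and the weights be rational. Replace each vertex by identical copies, in numbers proportional to $\lambda c_v$ on $A$ and to $c_v$ on $I$, and take an outcome of deficiency $0$. Copies of a vertex get equal values: otherwise the larger one is raised, so it has a tight edge, and the corresponding edge of the smaller one is violated. The matching of the copies gives both expansion properties.

For real data, use rational approximations. Some pattern of raised vertices and tight edges occurs infinitely often, and any outcome with that pattern is a $\lambda$-equilibrium.
\end{proof}

\subsection{The Comparison Lemma}

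Let $x,y$ be outcomes. If $x_u>y_u$ and $uv$ is tight at $x$, then $x_v=f_{uv}(x_u)<f_{uv}(y_u)\le y_v$. Thus
\begin{equation}\label{eq:flip}
N_x(\{u:x_u>y_u\})\subseteq\{v:x_v<y_v\}.
\end{equation}
Write $x\preceq y$ if $x\le y$ on $A$ and $x\ge y$ on $I$.

\begin{lemma}[Comparison Lemma]\label{lem:comp}
If $x$ is $(A,\alpha)$-expanding, $y$ is $(I,\beta)$-expanding and $\alpha\beta>1$, then $x\preceq y$.
\end{lemma}
\begin{proof}
Let $S=\{i\in A:x_i>y_i\}$ and $T=\{j\in I:x_j<y_j\}$. The vertices of $S$ are raised in $x$, and those of $T$ are raised in $y$. By \eqref{eq:flip}, $c(T)\ge\alpha c(S)$ and $c(S)\ge\beta c(T)$. So both sets are empty.
\end{proof}

\subsection{The Patching Lemma}

We will often increase reserves. The next lemma says that this is harmless as long as one good outcome survives.

\begin{lemma}[Patching Lemma]\label{lem:patch}
If $r'\ge r$ and $x,y\ge r'$ are outcomes, then $\df_r(x)\le\df_r(y)+2\df_{r'}(x)$.
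\end{lemma}
\begin{proof}
Let $P$, $Q$, $Z$ be the sets where $x>y$, $x<y$, $x=y$ respectively. Take a matching $M_x$ attaining $d=\df_{r'}(x)$ and a matching $M_y$ attaining $\df_r(y)$. Let $M_y$ miss $d_Q$ raised vertices of $Q$ and $d_Z$ raised vertices of $Z$.

On $P$ we have $x>r'$, so by \eqref{eq:flip} the matching $M_x$ has at least $|P|-d$ edges between $P$ and $Q$. Similarly, $M_y$ has at least $|Q|-d_Q$ such edges, and it has none between $Q$ and $Z$.

Combine the edges of $M_x$ between $P$ and $Q$ with the edges of $M_y$ inside $Z$. All of them are tight at $x$. They miss at most $|Q|-|P|+2d$ vertices of $P\cup Q$, and at most $d_Z+|P|-(|Q|-d_Q)$ raised vertices of $Z$. The sum is $2d+d_Q+d_Z$.
\end{proof}

\subsection{The Sandwich Lemma}\label{sec:sand}

By Lemma \ref{lem:comp}, a $\lambda$-equilibrium lies between the equilibria of larger and of smaller ratios. We now show that some vector with this property is cheap to find. That vector need not be an outcome.

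\begin{lemma}[Sandwich Lemma]\label{lem:sand}
Let $\lambda\in[1/5,5]$ and $\gamma\in(0,1]$. Consider a market with $m$ edges whose total weight is at most $C_0\ge2$ times its least weight. With $m(\gamma^{-1}\log C_0)^{O(1)}$ probes we can find a vector $z\ge r$ such that
\[
x\preceq z\preceq y
\]
for every $(A,\lambda e^\gamma)$-expanding outcome $x$ and every $(I,e^\gamma/\lambda)$-expanding outcome $y$.
\end{lemma}
We denote this vector by $\mathrm{Sandwich}(\lambda,\gamma)$.

\begin{proof}
Multiplying the weights on $A$ by $\lambda$ reduces to the case $\lambda=1$. Scale the weights so that the least is $1$, and let $C$ be their sum plus $2$. Put
\[
\rho=e^{\gamma/20},\quad k=\frac{\gamma}{20\ln C},\quad h=\Big(\frac{\gamma}{100C}\Big)^{1/k},\quad R=\ln\frac Ch,\quad\theta=\frac{\gamma}{20R}.
\]
The construction below is symmetric in the two sides, so it suffices to prove $x\preceq z$.

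\emph{An iteration on functions.} Fix non-decreasing cutoff functions $\chi_v:\mathbb R\to[0,1]$. Given functions $g_v:\mathbb R\to[-R,\ln(1/h)]$, define
\[
p_v=\chi_ve^{g_v},\qquad
\sigma_v(t)=h+\sum_{u\sim v}c_u\,p_u(f_{vu}(t)),\qquad
(Fg)_v=-(1-\theta)\ln\sigma_v .
\]
Since $h\le\sigma_v\le C/h$, the functions $(Fg)_v$ take values in the same range. The operator $F$ maps non-decreasing functions to non-decreasing functions. It is a contraction with factor $1-\theta$ in the supremum norm, because changing $g$ by at most $d$ changes $\sigma$ by a factor of at most $e^d$. So $J=\lceil\theta^{-1}\ln(10R)\rceil$ iterations from $g=0$ come within $1/10$ of the fixed point.

\emph{The algorithm.} Let $\chi_v$ be the indicator of $t\ge r_v$. Perform $J$ iterations, rounding values down to multiples of $\theta/10$ after each. Every $p_v$ is then a monotone step function with $O(R/\theta)$ jumps. An iteration needs only the images of the jump points across each edge. So the total number of probes is $O(mJR/\theta)$, which is within the claimed bound. The accumulated rounding error is at most $1/10$. Call the result $\hat g$ and put
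\[
z_v=\inf\{t\ge r_v:\hat g_v(t)\ge0\}.
\]
This is finite, since $\sigma_v(t)=h$ for large $t$.

\emph{Smoothing.} For the analysis, take $\nu>0$ and use continuous cutoffs. On $A$, the cutoff rises from $0$ at $r_v$ to $1$ at $r_v+\nu$. On $I$, it rises from $0$ at $r_v-\nu$ to $1$ at $r_v$. From now on $g,p,\sigma$ refer to the fixed point for these cutoffs. The functions $g_v$ and $p_v$ are continuous and non-decreasing. We will show that, for every $\nu$,
\begin{equation}\label{eq:goal}
p_i(x_i)\le\tfrac12\quad(i\in A),\qquad p_j(x_j)\ge2\quad(j\in I).
\end{equation}

This is enough. The value of the $J$-th iterate at $t$ depends on the cutoffs only at the images of $t$ along walks of length at most $J$. For all but finitely many $t$, none of these images is a reserve. For such a $t$ and all small $\nu$, we therefore have $|\hat g_v(t)-g_v(t)|\le1/5<\ln2$. By \eqref{eq:goal} and monotonicity, $\hat g_i<0$ on $[r_i,x_i)$ and $\hat g_j>0$ on $(x_j,\infty)$. Hence $x\preceq z$.

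To prove \eqref{eq:goal}, put
\[
U=\sum_{i\in A}c_i\,p_i(x_i)^k,\qquad W=\sum_{j\in I}c_j\,p_j(x_j)^{-k}.
\]
At the fixed point $p_v\sigma_v=\chi_v\sigma_v^\theta$. So $p_v\sigma_v\le\rho$ everywhere, and $p_j\sigma_j\ge1/\rho$ on $[r_j,\infty)$ for $j\in I$.

\emph{Expansion bounds $U$ by $W$.} If $ij$ is tight at $x$, then $p_i(x_i)p_j(x_j)\le p_i(x_i)\sigma_i(x_i)\le\rho$. For $s>0$, the agents with $p_i(x_i)^k>s$ are raised, and their tight neighbors satisfy $\rho\,p_j(x_j)^{-k}>s$. Apply expansion to this set of agents and integrate over $s$:
\begin{equation}\label{eq:UW}
e^\gamma U\le\rho W .
\end{equation}

\emph{The absence of violated edges bounds $W$ by $U$.} For $j\in I$ and $t\ge x_j$, Jensen's inequality and $C^k=\rho$ give
\[
p_j(t)^{-1-k}\le(\rho\sigma_j(t))^{1+k}\le\rho^3\Big(h^{1+k}+\sum_{i\sim j}c_i\,p_i(f_{ji}(t))^{1+k}\Big).
\]
Integrate against $k\,dp_j$ over $[x_j,\infty)$. Since $p_j(\infty)=h^{\theta-1}$ lies between $1/(\rho h)$ and $1/h$, we get
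\begin{equation}\label{eq:item}
p_j(x_j)^{-k}\le2h^k+k\rho^3\sum_{i\sim j}c_iE_{ij},
\qquad\text{where }E_{ij}=\int_{x_j}^\infty p_i(f_{ji}(t))^{1+k}\,dp_j(t).
\end{equation}
Now integrate $E_{ij}$ by parts and substitute $s=f_{ji}(t)$. The boundary terms are non-positive, and $f_{ji}(x_j)\le x_i$. Therefore
\[
E_{ij}\le\int_{-\infty}^{x_i}p_j(f_{ij}(s))\,d\big(p_i(s)^{1+k}\big).
\]
Summing over $j$, and using $\sigma_i\le\rho/p_i$ where $p_i>0$,
\[
\sum_{j\sim i}c_jE_{ij}\le\int_{-\infty}^{x_i}\sigma_i\,d\big(p_i^{1+k}\big)\le\rho\,\frac{1+k}{k}\,p_i(x_i)^k .
\]
Multiply \eqref{eq:item} by $c_j$ and sum over $j$. Using $1+k\le\rho$ and then \eqref{eq:UW},
\[
W\le2Ch^k+\rho^5U\le\frac\gamma{50}+e^{-0.7\gamma}W .
\]
As $1-e^{-0.7\gamma}\ge\gamma/2$, we obtain $U\le W\le1/25$. All weights are at least $1$ and $k\le1$, so \eqref{eq:goal} follows.
\end{proof}

For small markets we use the following consequence. A polynomial bound for exact equilibria was obtained by another method in \cite{Aziz}.

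\begin{corollary}\label{cor:exact}
In a market with $N$ vertices and unit weights, an outcome of deficiency $0$ can be found with $N^{O(1)}$ probes.
\end{corollary}
\begin{proof}
Let $\lambda=e^\gamma=\sqrt{1+1/N}$ and let $y$ be a $\lambda$-equilibrium. Since set sizes are integers, $y$ is $(A,1+1/N)$-expanding and $(I,1)$-expanding. So $\mathrm{Sandwich}(\lambda,\gamma)=y$. The theorems of Hall and Mendelsohn--Dulmage give $\df_r(y)=0$.
\end{proof}

\section{Markets with few unmatched vertices}\label{sec:near}

This section proves the following lemma.

\begin{lemma}[Small-Deficiency Lemma]\label{lem:near}
Let $\eta\in(0,1]$. In a market with unit weights, $N$ vertices and $m$ edges, an outcome of deficiency at most $\eta N$ can be found with $m\,\sub(m)\,\eta^{-O(1)}$ probes.
\end{lemma}

\subsection{Increasing the reserves}\label{sec:loss}

Call an edge \emph{active} if it is violated at the current reserve vector. The algorithm increases the reserves in steps until no edge is active, and outputs the final reserve vector. An inactive edge stays inactive.

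The \emph{loss} of a step from $r$ to $r'$ is the least $\df_r(y)$ over all outcomes $y\ge r'$. Let $r^0\le\dots\le r^T$ be the successive reserves, let $y^t\ge r^{t+1}$ attain the loss of step $t$, and let $y^T=r^T$. The Patching Lemma gives
\[
\df_{r^0}(y^t)\le\df_{r^0}(y^{t-1})+2\df_{r^t}(y^t).
\]
So \emph{the output has deficiency at most twice the total loss}.

Each step acts on a vertex set that no active edge leaves. To bound its loss, we may look only at this set and its active edges, since the rest of the active graph has an outcome of deficiency $0$.

To \emph{retire} a vertex is to increase its reserve until none of its edges is active. Increasing $d$ coordinates of an outcome increases its deficiency by at most $2d$. So retiring $d$ vertices adds at most $2d$ to the loss.

\subsection{One round}

Let $\Delta=80$. For every $M\ge1$, fix a bipartite graph $H_M$ with $2M$ \emph{left nodes}, $M$ \emph{right nodes} and degrees at most $\Delta$, such that any set of at least $M/4$ left nodes has an edge to any set of at least $M/4$ right nodes. Such a graph exists: the union of $40$ random two-to-one maps fails with probability at most $8^M(3/4)^{10M}<1$.

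An \emph{$L$-routing} of $H_M$ places each left node at an agent and each right node at an item, with repetitions allowed. We write $\pi(a)$ for the location of node $a$. The routing also assigns, to all but at most $M/50$ edges $ab$ of $H_M$, a path of at most $L$ active edges from $\pi(a)$ to $\pi(b)$.

\begin{lemma}[Round Lemma]\label{lem:round}
Consider a market with $N$ vertices and $m$ edges, all active. Given an $L$-routing of $H_M$ and $\Gamma\in(0,1/10]$, there is a step of loss at most $7\Gamma N$ that makes an edge inactive on at least $M/50$ of the paths.

The step calls Lemma \ref{lem:near} once, with $\eta=1/150$, on a market with at most $\Delta M$ edges whose probes each cost at most $L$ original probes. It makes $(m+M)(\Gamma^{-1}L\log(N+M))^{O(1)}$ other probes.
\end{lemma}

The idea is to solve a small market on $H_M$ and propagate its solution along the paths. We then vary the ratio $\lambda$ in the large market until its equilibrium has passed some, but not most, of the propagated values. The expansion of $H_M$ forces many paths to contain an edge that is no longer a constraint. Light auxiliary vertices keep the equilibrium from passing many values at once. Put
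\[
\Theta=\Delta M(L+1),\qquad\omega=\frac{\Gamma^2N}{\Theta},\qquad K=\Big\lceil\frac{1200\Delta(L+1)}{\Gamma}\Big\rceil,\qquad\gamma=\frac\Gamma K .
\]

\begin{framed}
\noindent\textbf{Algorithm 1: one round.}
\begin{enumerate}
\item Let $z=\mathrm{Sandwich}(1,\Gamma)$.
\item Form a market on the nodes and routed edges of $H_M$. A left node $a$ has reserve $z_{\pi(a)}$, and a right node $b$ has reserve $r_{\pi(b)}$. The map of an edge is the composition of the maps along its path; it is decreasing because the path has odd length. Find an outcome $\xi$ of deficiency at most $M/50$.
\item For each routed edge $ab$ with path $v_0,\dots,v_\ell$, put $t_0=\xi_a$ and $t_{s+1}=f_{v_sv_{s+1}}(t_s)$. Call each pair $(v_s,t_s)$ a \emph{tag}. A vertex is \emph{crowded} if it has more than $\Theta/(\Gamma N)$ tags, counted with multiplicity.
\item Form the \emph{enlarged market}: for each tag $(v,t)$ with $v$ not crowded, attach to $v$ a new leaf $w$ with weight $\omega$, reserve $0$ and $f_{vw}(s)=t-s$. In this market compute $z^k=\mathrm{Sandwich}(e^{(2k-1)\gamma},\gamma)$ for all $|k|\le K+2$.
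\item Let $k\in[-K-1,K+1]$ be the largest index such that at least $M/2$ left nodes satisfy $\xi_a\le z^{k+1}_{\pi(a)}$. Let $\lo$ and $\hi$ be the coordinatewise minimum and maximum of $z^k$ and $z^{k+1}$.
\item In the original market set $r'_v=\max\big(\lo_v,\max_{u\sim v}f_{uv}(\hi_u)\big)$. Then retire the crowded vertices.
\end{enumerate}
\end{framed}

\begin{proof}[Proof of Lemma \ref{lem:round}]
There are at most $\Theta$ tags, so the probe bound follows from the Sandwich Lemma. At most $\Gamma N$ vertices are crowded. The leaves at any one vertex weigh at most $\Gamma$ in total, and the enlarged market weighs at most $2N$.

For each integer $l$, let $y^l$ be an $e^{2l\gamma}$-equilibrium of the enlarged market. Then
\begin{equation}\label{eq:chain}
y^l\preceq z^l\preceq y^{l-1}.
\end{equation}
Restricted to the original market, $y^l$ is $(A,e^{2l\gamma}-\Gamma)$-expanding and $(I,e^{-2l\gamma}-\Gamma)$-expanding. Since $e^{2\Gamma}-\Gamma\ge e^\Gamma$, we have on the original vertices
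\begin{equation}\label{eq:ends}
z^{K+1}\preceq y^K\preceq z\preceq y^{-K}\preceq z^{-K}.
\end{equation}
At most $M+M/50$ left nodes are raised in $\xi$. The others satisfy $\xi_a=z_{\pi(a)}\le z^{-K}_{\pi(a)}$. So the index $k$ of step 5 exists.

\emph{The loss.} By \eqref{eq:chain}, $\lo\le y^k\le\hi$. Since $y^k$ violates no edge, $y^k\ge r'$ before the retirements. Its restriction is $(1-5\Gamma)$-expanding on both sides, so it has deficiency at most $5\Gamma N$ by Hall and Mendelsohn--Dulmage. The retirements add at most $2\Gamma N$.

\emph{Few tags are undecided.} Let $y=y^{k-1}$ and $y'=y^{k+2}$, so that $y'\preceq y$. Call a tag $(v,t)$ at an uncrowded vertex \emph{undecided} if $t$ lies strictly between $y_v$ and $y'_v$. In the enlarged market, let $S$ be the set of vertices on the agent side with $y>y'$, and let $T$ be the set of vertices on the item side with $y<y'$. By \eqref{eq:flip}, $N_y(S)\subseteq T$ and $N_{y'}(T)\subseteq S$.

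Consider the leaf $w$ of an undecided tag at an agent $v$, so that $y'_v<t<y_v$. Then $y'_w>0$. At $y$ the only edge of $w$ is not tight, so expansion forces $y_w=0$. Thus $w\in T\setminus N_y(S)$. Likewise, the leaf of an undecided tag at an item lies in $S\setminus N_{y'}(T)$.

Let $W_T$ and $W_S$ be the total weights of these two kinds of leaves, and let $\lambda=e^{2(k-1)\gamma}\ge1/2$. Expansion gives
\[
\lambda c(S)\le c(T)-W_T,\qquad e^{-6\gamma}c(T)\le\lambda\big(c(S)-W_S\big).
\]
Hence $W_T+\lambda W_S\le6\gamma\,c(T)\le12\gamma N$. So the number of undecided tags is at most $24\gamma N/\omega\le M/50$.

\emph{Tags alternate along good paths.} Let $r'$ now denote the final reserves of the round. Call a tag $(v,t)$ \emph{covered} if $t\le r'_v$, and \emph{high} if $t\ge\hi_v$. We note three facts.
\begin{itemize}
\item A tag at an uncrowded vertex that is not undecided is covered or high, by \eqref{eq:chain}.
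\item The neighbors of a high tag on its path are covered, by step 6.
\item If two consecutive tags are covered, the edge between them becomes inactive.
\end{itemize}
Call an edge of $H_M$ \emph{good} if it is routed, its path has no undecided tag, and its whole path stays active. Such a path has no crowded vertex, and it has an even number of tags. The three facts give:
\begin{itemize}
\item[(a)] If the first tag of a good edge is covered, its last tag is not covered.
\item[(b)] If the first tag of a good edge is high, its last tag is covered.
\end{itemize}

\emph{Many paths lose an edge.} Suppose that fewer than $M/50$ do. Then at most $3M/50$ edges of $H_M$ are not good. Call a node good if all its edges are good.

Let $X$ be the set of good left nodes with $\xi_a\le r'_{\pi(a)}$. On $A$ we have $\lo=z^{k+1}$, so step 5 gives $|X|\ge M/2-3M/50\ge M/4$.

Let $Y$ be the set of good right nodes with $\xi_b\le r'_{\pi(b)}$. Fix a tight matching of $\xi$ that misses at most $M/50$ raised nodes. A good right node belongs to $Y$ if it is not raised. By (b), it also belongs to $Y$ if it is matched by an edge whose first tag is high, because the last tag of a tight edge has value $\xi_b$.

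Fewer than $M/2$ good matching edges have a first tag that is not high. Indeed, if $k=K+1$, then all first tags are high by \eqref{eq:ends}. Otherwise, fewer than $M/2$ left nodes have $\xi_a\le z^{k+2}_{\pi(a)}$. Every other left node has $\xi_a>y'_{\pi(a)}$, and on a good edge this implies $\xi_a\ge y_{\pi(a)}\ge\hi_{\pi(a)}$. Altogether,
\[
|Y|\ge M-\tfrac{3M}{50}-\tfrac M{50}-\tfrac M2\ge\tfrac M4 .
\]
So $H_M$ has an edge $ab$ from $X$ to $Y$. This edge is good and its first tag is covered. It is not violated at $\xi$, so its last tag has value at most $\xi_b$ and is covered too. This contradicts (a).
\end{proof}

\subsection{One stage}

A \emph{stage} works on one connected component of the active graph. In this subsection the component has sides $A$ and $I$, $m$ edges, and $N\le m+1$ vertices. The stage has parameters $B<m$ and $\varphi\in(0,1]$, and an integer $L\ge2\ln N/\ln(1+\varphi)$. Put $M=\lceil m/B\rceil$ and $\kappa=1/(100\Delta)$.

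\begin{lemma}[Stage Lemma]\label{lem:stage}
Using at most $Q=O(BL^2\log m)$ rounds with $\Gamma=\varphi/(10Q)$, followed by retirements, we can split the component into active components that each contain at most $(1-\kappa)|A||I|$ agent--item pairs. The total loss is at most $3\varphi N$.
\end{lemma}
\begin{proof}
A \emph{flow} assigns non-negative masses to simple active paths from $A$ to $I$ with at most $L$ edges. Each pair of endpoints must get mass at most $1/(|A||I|)$, and the total mass must be at least $1-\kappa$. Let $w_e$ be the mass through edge $e$. As long as a flow exists, choose one maximizing
\[
\Psi(w)=\sum_ew_e(1-\ln w_e),
\]
derive a routing from it as follows, and perform a round.

\emph{The routing.} Place the nodes of $H_M$ independently and uniformly on their sides. Route each edge independently, choosing each path between its endpoints with probability $|A||I|$ times the mass of the path. An edge stays unrouted with probability at most $\kappa$.

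Condition on the path of one edge of $H_M$. At most $2\Delta$ edges share a node with it, including itself, and all others are independent of it. So the expected number of paths through $e$ is at most $2\Delta(1+Mw_e)$. Drop every path that contains an edge $e$ carrying more than $(2\Delta L/\kappa)(1+Mw_e)$ paths. By Markov's inequality, a given path is dropped with probability at most $\kappa$. Thus some choice leaves at most $2\kappa\Delta M=M/50$ edges without a path. Finding such a choice takes no probes.

\emph{The number of rounds.} Let $D$ be the set of edges that the round makes inactive. It meets at least $M/50$ paths, so
\begin{equation}\label{eq:prog}
\frac{|D|}M+\sum_{e\in D}w_e\ge\frac{\kappa}{100\Delta L}.
\end{equation}
Let $w'$ come from any flow that exists after the round. That flow was also available before the round, and flows form a convex set. The optimality of $w$ implies that $w'_e=0$ whenever $w_e=0$, and that $\sum_e(w'_e-w_e)\ln w_e\ge0$. Therefore
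\[
\Psi(w)-\Psi(w')\ge\sum_{e:\,w_e>0}\Big(w'_e\ln\frac{w'_e}{w_e}-w'_e+w_e\Big)\ge\sum_{e\in D}w_e ,
\]
since every term is non-negative and $w'=0$ on $D$.

We have $w_e\le1$, $\sum_ew_e\le L$, and $t(1-\ln t)\le t\ln m+1/m$ for all $t\ge0$. So $0\le\Psi\le L\ln m+1$. The terms $|D|/M$ add up to at most $B$ over all rounds. By \eqref{eq:prog} there are $O(L(B+L\log m))$ rounds. Their total loss is at most $\varphi N$.

\emph{Splitting.} When no flow exists, fewer than $(1-\kappa)|A||I|$ agent--item pairs are within active distance $L$. Grow a ball around any vertex until its next layer has at most $\varphi$ times the size of the ball. Retire that layer, set the ball aside, and repeat on the remaining vertices. Each ball has radius at most $\ln N/\ln(1+\varphi)\le L/2$, so it contains fewer than $(1-\kappa)|A||I|$ pairs. At most $\varphi N$ vertices are retired.
\end{proof}

\subsection{The recursion}

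\begin{proof}[Proof of Lemma \ref{lem:near}]
Let $m_0\ge3$ bound the number of edges in the outermost call. In all calls use the same value
\[
B=\max\big(4\Delta^2,\ \exp\sqrt{\ln m_0\ln\ln m_0}\big).
\]
On an active component with at most $B$ edges, increase the reserves to the outcome given by Corollary \ref{cor:exact}. This has loss $0$ and takes $B^{O(1)}$ probes per edge. On a larger component, run a stage and continue with the resulting components.

By the Stage Lemma, each vertex and edge takes part in $O(\log m_0)$ stages. Take $\varphi=\eta/(C\log m_0)$ for a large constant $C$, and $L=O(\varphi^{-1}\log m_0)$. By Section \ref{sec:loss}, the output has deficiency at most $\eta N$.

Let $\tau(m)$ be the worst-case number of probes per edge on markets with at most $m$ edges when $\eta=1/150$. A stage on $m$ edges makes $O(BL^2\log m_0)$ recursive calls. Each has at most $\Delta M\le2\Delta m/B\le m/\sqrt B$ edges, so the factor $B$ cancels in their total size. For general $\eta$, the number of probes per edge is therefore at most
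\[
(\eta^{-1}\log m_0)^{O(1)}\big(\tau(m/\sqrt B)+B^{O(1)}\big).
\]
The recursion has depth $O(1+\log m_0/\log B)$, and all inner calls use $\eta=1/150$. Hence
\[
\tau(m_0)\le B^{O(1)}(\log m_0)^{O(1+\log m_0/\log B)}=\sub(m_0),
\]
and the lemma follows.
\end{proof}

\section{Markets with slack}\label{sec:slack}

In cake cutting no agent may be left unmatched. We now remove the exceptions left by Lemma \ref{lem:near}, at the price of a gap between the two expansion ratios.

\begin{theorem}\label{thm:market}
Let $1\le\alpha<\alpha'\le2$. In a market with unit weights and $m$ edges, an outcome that is both $(A,\alpha)$-expanding and $(I,1/\alpha')$-expanding can be found deterministically with $m\,\sub(m)\,(\alpha'-\alpha)^{-O(1)}$ probes.
\end{theorem}

\subsection{The Repair Lemma}

Isolated vertices stay at their reserves, so we assume there are none. For an outcome $x$, let $D_A(x,a)$ be the maximum of $a|S|-|N_x(S)|$ over all sets $S$ of raised agents, including the empty set. Define $D_I(x,b)$ in the same way for items.

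\begin{lemma}[Repair Lemma]
Let $a,b\in[1/4,2]$ with $ab\le1$, and let $\gamma\in(0,1/100]$. Given an outcome $x$ with $D=D_A(x,a)$, we can use $m\,\sub(m)\,\gamma^{-O(1)}$ probes to find an outcome $x'$ with
\[
D_A(x',a-3\gamma)\le D/10,\qquad D_I(x',b)\le D_I(x,b)+D/10 .
\]
\end{lemma}
\begin{proof}
Use the reserves $\tilde r$ that equal $r$ on $A$ and $x$ on $I$. Let $q=\lceil1/\gamma\rceil$, and choose an integer $p$ with $p/q\in[a-3\gamma,a-2\gamma]$. With respect to $\tilde r$, let $y$ be a $(p/q)$-equilibrium and let $y'$ be an $(a-\gamma)$-equilibrium. No item is raised in $x$ with respect to $\tilde r$, so $y\preceq x$ by the Comparison Lemma. The Sandwich Lemma finds a vector $z$ with
\[
y'\preceq z\preceq y\preceq x .
\]

\emph{Only a small set needs to change.} Let $Z=\{v:z_v\ne x_v\}$. Outside $Z$ we have $y=x$. Also $Z\subseteq S\cup T$, where $S=\{i\in A:y'_i<x_i\}$ and $T=\{j\in I:y'_j>x_j\}$. By \eqref{eq:flip},
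\[
a|S|-D\le|T|\le(a-\gamma)|S| .
\]
So $|S|\le D/\gamma$ and $|Z|\le3D/\gamma$.

\emph{Solving on $Z$.} Define reserves $r'$ by $r'=x$ outside $Z$, and
\[
r'_v=\max\Big(\tilde r_v,\ \max_{u\sim v,\ u\notin Z}f_{uv}(x_u)\Big)\qquad(v\in Z).
\]
Then $y\ge r'\ge\tilde r$, and only edges inside $Z$ can be violated at $r'$.

Replace every agent by $p$ copies and every item by $q$ copies. In the copied market $\df_{\tilde r}(y)=0$, by Hall and Mendelsohn--Dulmage. Apply Lemma \ref{lem:near} to the copies of $Z$, with reserves $r'$ and $\eta=\gamma/1200$. There are at most $2q|Z|$ such copies, so the deficiency is at most $d=qD/200$.

Lower all copies of each vertex to their least value. No edge becomes violated, and a copy with a tight edge already had this value, so the deficiency does not grow. Extending by $x$ outside $Z$ gives an outcome $x'$ of the original market. By the Patching Lemma, $\df_{\tilde r}(x')\le2d$ in the copied market.

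\emph{The agents.} Every set $S'$ of raised agents satisfies $q|N_{x'}(S')|\ge p|S'|-2d$. So $D_A(x',p/q)\le2d/q\le D/10$.

\emph{The items.} Let $T'$ be a set of items with $x'_j>r_j$. Split it into $T_1$, where $x'>x$, and $T_0$, where $x'=x$. Since $q/p\ge b$, we have $|N_{x'}(T_1)|\ge b|T_1|-2d/p$. By \eqref{eq:flip}, all these neighbors have $x'_i<x_i$.

The set $N_x(T_0)$ has at least $b|T_0|-D_I(x,b)$ agents, and all of them have $x'_i\ge x_i$. Those with equality belong to $N_{x'}(T_0)$. An agent with $x'_i>x_i$ is raised, and by \eqref{eq:flip} she has no tight edge at $x'$, because $x'\ge x$ on $I$. So there are at most $2d/p$ such agents. In total,
\[
|N_{x'}(T')|\ge b|T'|-D_I(x,b)-4d/p .
\]
As $p\ge q/5$, we have $4d/p\le D/10$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:market}]
Let $\lambda=\sqrt{\alpha\alpha'}$ and $\delta=\ln(\lambda/\alpha)$. Start with $a=\lambda$, $b=1/\lambda$ and the outcome obtained by retiring all items. Then $D_A+D_I=O(m)$.

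Repeatedly apply the Repair Lemma to the side with the larger of $D_A$ and $D_I$, and decrease that side's ratio by $3\gamma$. Each application multiplies $D_A+D_I$ by at most $3/5$. After $J=O(\log(m/\delta))$ applications, the sum is at most $\delta/20$.

With $\gamma=\delta/(100J)$, each ratio has dropped by at most $\delta/20$. A non-empty set has size at least $1$, so the outcome is $(A,\lambda-\delta/10)$-expanding and $(I,1/\lambda-\delta/10)$-expanding. These ratios are at least $\lambda e^{-\delta}=\alpha$ and $e^{-\delta}/\lambda=1/\alpha'$.
\end{proof}

\subsection{The Trim subroutine}

We return to the cake. An \emph{item} is now a piece of positive length, together with an order in which it is continuously cut away. Let $X_j(s)$ be what remains of item $j$ after length $s$ is removed. Put $f_{ji}(s)=V_i(X_j(s))$ and extend this function to $\mathbb R$ with slope $-1$. For hungry agents it is a decreasing homeomorphism. All reserves are $0$. Once the agents have evaluated the intervals that make up the items, a probe takes $O(1)$ queries.

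Let $\mathrm{Trim}(\alpha,\alpha')$ denote Theorem \ref{thm:market} applied to this market. We use it only when the number of items exceeds $\alpha'$ times the number of agents. By expansion on $I$, the number of trimmed items is at most $\alpha'$ times the number of agents, so some item stays whole. Hence every agent has $x_i>0$ and is raised.

By expansion on $A$ and Hall's theorem, some tight matching covers all agents. Agent $i$ values her matched item at $x_i$ and every item at most $x_i$. So \emph{every such matching is an envy-free allocation}.

\section{Connected pieces and $n$ agents}\label{sec:con}

Put
\[
\delta=\frac1{4+\log_2n},\qquad q=\lceil e^{2\delta}n\rceil,\qquad M_n=2n+q,\qquad R=\Big\lceil\frac{4\ln n}\delta\Big\rceil+1,
\]
and let $\alpha_t=e^{\delta(1-t/R)}$ for $0\le t\le R$. Note that $M_n\le4n$ and $M_n=(3+o(1))n$.

After iteration $t\ge1$, the protocol has utilities $x_i$ and at most $2n$ disjoint \emph{kept intervals}, with two properties:
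\begin{itemize}
\item Agent $i$ values every kept interval at most $x_i$.
\item Every set $S$ of agents has at least $\alpha_t|S|$ tight neighbors among the kept intervals.
\end{itemize}
Initially $x=0$ and nothing is kept. Agent $i$ is \emph{poor} if $x_i<1/M_n$.

\begin{framed}
\noindent\textbf{Algorithm 2: connected pieces.}

\noindent For $t=1,\dots,R$, as long as some agent is poor:
\begin{enumerate}
\item Distribute $q$ tickets among the poor agents as evenly as possible.
\item Form items by Lemma \ref{lem:sweep}. An item that contains a kept interval is cut away from the left until that interval begins, and then from the right. Other items are cut away from the right.
\item Run $\mathrm{Trim}(\alpha_t,\sqrt{\alpha_t\alpha_{t-1}})$, and keep at most $2n$ of the resulting intervals.
\end{enumerate}
Output a tight matching that covers all agents.
\end{framed}

\begin{lemma}\label{lem:sweep}
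With $O(n^2)$ queries we can form at most $M_n$ disjoint intervals, the items, such that:
\begin{itemize}
\item each kept interval lies in an item, and no item contains two of them;
\item each ticket has its own item, worth at least $1/M_n$ to the ticket's holder.
\end{itemize}
\end{lemma}
\begin{proof}
Sweep the cake from left to right. Each agent with an unused ticket marks value $1/M_n$ from the current position. Consider the leftmost mark.

If it lies beyond the start of the second kept interval ahead, end the current item at that start and use no ticket. Otherwise end the item at the mark, or at the end of the kept interval if the mark is in the interior of one, and use one ticket of the agent who made the mark.

Ticket holders are poor, so they value each kept interval below $1/M_n$. Thus an agent who still has a ticket values the swept part at most $1/M_n$ for each used ticket plus $1/M_n$ for each kept interval passed. This totals at most $(q-1+2n)/M_n=1-1/M_n$, so she can make her next mark.

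When all tickets are used, let each remaining kept interval be an item.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:con}]
There are at least $q>e^\delta n$ items, so Trim applies. Every trimmed item is an interval.

\emph{Keeping $2n$ intervals is enough.} By expansion and Hall's theorem, there is a fractional assignment on tight edges in which each agent has load $\alpha_t$ and each item has load at most $1$. Take an extreme point of the set of these assignments. Each component of its support has at most one item of load below $1$, since otherwise we could shift load in both directions along a path between two of them. So a component with $s$ agents has at most $\lceil\alpha_ts\rceil\le2s$ items. Keep the items of the support.

\emph{Utilities never decrease.} In iteration $t\ge2$, consider the vector that gives the agents their old utilities, trims each item down to its kept interval, and removes the other items entirely. It is an $(A,\alpha_{t-1})$-expanding outcome. Since $\alpha_{t-1}>\sqrt{\alpha_t\alpha_{t-1}}$, the Comparison Lemma shows that the new utilities are at least the old ones.

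\emph{The poor become fewer.} At most $e^\delta n$ items are trimmed. So at least $q-e^\delta n\ge\delta q/2$ tickets have an item that stays whole, and their holders are no longer poor. If there were $s$ poor agents, each held at most $2q/s$ tickets. So at least $\delta s/4$ of them stop being poor. Since $n(1-\delta/4)^R<1$, nobody is poor at the end.

There are $O(\log^2n)$ calls to Trim. Each has $O(n^2)$ edges and a gap of $1/(\log n)^{O(1)}$ between its ratios. The total is $n^2\sub(n)$ queries.
\end{proof}

\section{Disconnected pieces and $n$ agents}\label{sec:dis}

Repeating Theorem \ref{thm:con} on the remainder, as in the Strong Reduction Lemma of \cite{SHA}, would bring every agent's value close to $1/n$. To shrink the remainder itself at a geometric rate, we attach unwanted pieces to wanted ones. Let $\mu=\sum_iV_i$.

Let $C$ be the unallocated cake, and suppose that every agent's value of $[0,e]$ is known for each endpoint $e$ of $C$. We can then treat $C$ as one interval by joining its parts, and each query on it takes $O(1)$ real queries.

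\begin{framed}
\noindent\textbf{Algorithm 3: allocating a constant fraction of $C$.}
\begin{enumerate}
\item Cut $8n$ disjoint items from $C$, each of $\mu$-measure at least $\mu(C)/(16n)$.
\item Run $\mathrm{Trim}(1,4/3)$ with three copies of each agent. Let $Y_i^1,Y_i^2,Y_i^3$ be the pieces matched to the copies of $i$. Choose $n$ unmatched, untrimmed items $T_1,\dots,T_n$.
\item Run $\mathrm{Trim}(1,4/3)$ for the $n$ agents on the \emph{short} items $Y_i^1,Y_i^2$ and the \emph{long} items $Y_i^3\cup T_i$. In a long item, $Y_i^3$ is cut away before $T_i$.
\item Allocate by a tight matching that covers all agents and uses as many long items as possible.
\end{enumerate}
\end{framed}

\begin{lemma}\label{lem:shrink}
Algorithm 3 uses $n^2\sub(n)$ queries. Its allocation is envy-free and has total $\mu$-measure at least $\mu(C)/48$.
\end{lemma}
\begin{proof}
For step 1, let each agent cut $C$ into $16n$ parts of equal value to her. Each cell of the common refinement has $\mu$-measure at most $\mu(C)/(16n)$. Group consecutive cells greedily into items of measure between $\mu(C)/(16n)$ and $\mu(C)/(8n)$. This yields at least $8n$ items, and binary search finds them with $O(n^2\log n)$ queries. In step 2, $3n$ items are matched and at most $4n$ are trimmed, so the items $T_i$ exist.

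Let $u_i$ be agent $i$'s value for her best piece after step 2. She values each of $Y_i^1,Y_i^2,Y_i^3$ at exactly $u_i$, and every piece of step 2 at most $u_i$. In the market of step 3, give the agents the utilities $u_i$, leave the short items whole, and remove the long items entirely. This is an $(A,2)$-expanding outcome. By the Comparison Lemma, step 3 returns utilities $x_i\ge u_i$.

Every long item retains all of its $T_i$. Indeed, a trimmed long item is tight with some agent $k$, so what remains of it is worth $x_k\ge u_k\ge V_k(T_i)$ to her. A proper part of $T_i$ would be worth less.

Suppose that $t$ long items are trimmed. By expansion, a tight matching covers at least $3t/4$ of them, and by Mendelsohn--Dulmage it can also cover all agents. If $Y_i^3\cup T_i$ is not trimmed, then $x_i>u_i$, so agent $i$ can be matched only to a long item. Hence step 4 allocates at least $\max(3t/4,\,n-t)\ge n/3$ long items. Each has $\mu$-measure at least $\mu(C)/(16n)$.
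\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dis}]
Apply Algorithm 3 to the current remainder $\lceil48\ln(n/\epsilon)\rceil$ times. Each application creates $O(n)$ endpoints, and we evaluate them with $O(n^2)$ queries. By additivity, the union of the allocations is envy-free.

Since $\mu([0,1])=n$, the final remainder has $\mu$-measure at most $\epsilon$, so it is worth at most $\epsilon$ to each agent. Every agent holds the best of $n$ pieces whose values sum to at least $1-\epsilon$, so she gets at least $(1-\epsilon)/n$.
\end{proof}

\section{A lower bound for $n$ agents}\label{sec:low}

\begin{proof}[Proof of Theorem \ref{thm:low}]
Run the protocol on uniform valuations. All $n$ output pieces have the same positive length. Suppose that agent $i$ was asked $q_i$ queries. The points in these queries and their answers split the cake into at most $2q_i+1$ cells.

Suppose that a cell meets two of the pieces in positive length. One of the two is $X_j$ for some $j\ne i$. Within that cell, move a little of agent $i$'s value from outside $X_j$ into $X_j$, keeping her density positive. No answer changes, so the output is the same. But now $i$ envies $j$, a contradiction.

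So each cell meets at most one piece in positive length, and $2q_i+1\ge n$. Summing over $i$ gives the theorem.
\end{proof}

\section{Future Work}

Our protocols do not allocate the entire cake, and they are not exactly proportional. In particular, they do not settle the question of \cite{SHA} about connected allocations that are both envy-free and proportional. The question that they suggest most directly is:
\begin{quote}
Can a protocol, possibly randomized, divide the entire cake without envy using $n^{2+o(1)}$ queries?
\end{quote}
A cubic lower bound for complete allocations has been announced; see the discussion in \cite{FH}. By Theorem \ref{thm:dis}, any such bound must come from the requirement that the remainder be exactly empty, since a remainder of value $2^{-n^{o(1)}}$ is reachable with $n^{2+o(1)}$ queries. It would also be interesting to replace $\sub(n)$ by a polylogarithmic factor.

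\appendix
\section{Intervals of value zero}\label{app}

\begin{lemma}
If Theorems \ref{thm:con} and \ref{thm:dis} hold for hungry agents, then they hold for all non-atomic valuations.
\end{lemma}
\begin{proof}
Let $F_i(x)=V_i([0,x])$. At the cost of a factor of $2$, we may assume that each query either evaluates $F_i$ or asks for a point at which $F_i$ takes a given value. We may also assume that the protocol ends by evaluating every $F_i$ at every output endpoint, which is within the stated bounds.

We simulate an infinite sequence of runs of the protocol in parallel. In each run, each agent has a finite table of pairs (position, value). The table starts with $(0,0)$ and $(1,1)$ and is strictly increasing in both coordinates. We maintain that each table entry converges, along the sequence of runs, to a point on the graph of the true $F_i$.

At each step, pass to a subsequence in which the next query has the same type and agent, its argument has the same rank in the table, and the arguments converge. If the argument is already in the table, answer from the table. Otherwise it lies strictly between two consecutive entries, whose limits are $(x_-,F_i(x_-))$ and $(x_+,F_i(x_+))$. Ask the real agent one query, at the limit of the arguments.
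\begin{itemize}
\item For an evaluation, the answer lies in $[F_i(x_-),F_i(x_+)]$.
\item For a mark, replace the answer by the nearest point of $[x_-,x_+]$. By monotonicity this is still a correct answer.
\end{itemize}
In both cases we can give the runs answers that lie strictly between their two table entries and converge to the real answer.

Each run is consistent with a hungry profile, obtained by linear interpolation of its tables. So all runs stop within the query bound, with a bounded number of output intervals. Pass to a final subsequence in which the outputs converge, and return the limit. Disjointness up to endpoints, envy-freeness, and the bounds on values and on the remainder are non-strict linear inequalities in the table entries. They therefore hold in the limit for the true valuations.
\end{proof}

\end{document}
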